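\documentclass{amsart}
\usepackage{amssymb,amsthm}

\def\ca{\mathcal{A}}
\def\cb{\mathcal{B}}
\def\cq{\mathcal{Q}}
\def\cu{\mathcal{U}}
\def\cy{\mathcal{Y}}
\def\cz{\mathcal{Z}}
\def\fK{\mathfrak{K}}
\def\fL{\mathfrak{L}}
\def\fM{\mathfrak{M}}
\def\fm{\mathfrak{m}}
\def\fS{\mathfrak{S}}
\def\fs{\mathfrak{s}}
\def\ls{\lambda^{\sharp}}
\def\lf{\lambda^{\flat}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title{On sums of three squares of primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that at most $O(N^{1/2+\epsilon})$ of the integers up to $N$ which
satisfy the natural congruence conditions fail to be sums of three squares of
primes. The previous exponent, due to Harman and Kumchev, was $17/20$. The
expected asymptotic formula holds outside a set of the same size, and its
analogue for four squares holds with $O(N^{\epsilon})$ exceptions.
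\end{abstract}

\maketitle

\section{Introduction}

Let
\[
\ca_3=\{n\in\mathbb N: n\equiv 3 \ (\mathrm{mod}\ 24),\ 5\nmid n\},
\]
and let $E_3(N)$ count the $n\le N$ in $\ca_3$ which are not sums of three
squares of primes. One expects that $E_3(N)=O(1)$. More precisely, for $j=3,4$
put
\begin{gather*}
\mathcal R_j(n)=\sum_{p_1^2+\dots+p_j^2=n}(\log p_1)\cdots(\log p_j),\\
\fS_j(n)=\prod_p\sum_{k\ge0}\ \sideset{}{^*}\sum_{a\bmod p^k}
e\Big(\frac{-an}{p^k}\Big)
\bigg(\frac1{\phi(p^k)}\sideset{}{^*}\sum_{x\bmod p^k}
e\Big(\frac{ax^2}{p^k}\Big)\bigg)^j,
\end{gather*}
where $e(x)=\exp(2\pi ix)$ and a star restricts a sum to reduced residues.
With $\kappa_3=\pi/4$ and $\kappa_4=\pi^2/16$, the circle method predicts that
\begin{equation}\label{asy}
\mathcal R_j(n)=\kappa_j\fS_j(n)n^{j/2-1}+O\big(n^{j/2-1}(\log n)^{-A}\big)
\end{equation}
for every fixed $A>0$.

Hua \cite{Hua} showed that $E_3(N)=o(N)$, and Leung and Liu \cite{LL} were the
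first to save a power of $N$. A series of improvements led to
$E_3(N)\ll N^{7/8+\epsilon}$ in work of Kumchev \cite{Ku} and Ren \cite{Ren}.
Harman and Kumchev \cite{HK1,HK2} then brought in a sieve, giving up the
asymptotic formula, and reached
\[
E_3(N)\ll N^{17/20+\epsilon}.
\]
To our knowledge this has not been improved. The problem of four squares has
moved further. Kumchev and Zhao \cite{KZ} lowered the exponent $7/20$ of
\cite{HK2} to $11/32$, and Green and Peluse \cite{GP} have now shown that every
large $n\equiv4\pmod{24}$ is a sum of four squares of primes. They report a
related proof by Ding, Li, Liu, Sun and Zhao. The argument in \cite{GP} counts
representations of a special shape and does not give \eqref{asy}.

We prove the following results, all unconditionally.

\begin{theorem}\label{th1}
For every $\epsilon>0$ we have $E_3(N)\ll N^{1/2+\epsilon}$.
\end{theorem}

\begin{theorem}\label{th2}
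Let $A,\epsilon>0$. Then \eqref{asy} holds with $j=3$ for all but
$O(N^{1/2+\epsilon})$ integers $n\le N$.
\end{theorem}

A part of the same argument applies to four squares.

\begin{theorem}\label{th3}
Let $A,\epsilon>0$. Then \eqref{asy} holds with $j=4$ for all but
$O(N^{\epsilon})$ integers $n\le N$.
\end{theorem}

We do not prove the conjecture $E_3(N)=O(1)$. The exponent $1/2$ is what the
usual mean square argument would give if one had square-root cancellation on
the minor arcs. A bound $E_3(N)=o(N^{1/2}/\log N)$ would already contain the
theorem of Green and Peluse.

\section{The Method}

Fix $\sigma$ with $0<\sigma\le10^{-3}$, let $N$ be large, and put
\[
P=N^{1/2},\quad R=P^{\sigma},\quad L=\log N,\quad \ell=L/\log L,\quad
\cb=\mathbb Z\cap(N/8,N/4].
\]
The letters $c$ and $C$ stand for small and large positive absolute constants,
which may change from line to line. Estimates containing $\epsilon$ hold for
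every $\epsilon>0$. Implied constants may depend on fixed parameters such as
$\epsilon,\sigma,A,B$. We write $\tau$ for the divisor function, $\omega$ for
the number of distinct prime factors, and $c_q$ for Ramanujan's sum. We shall
bound the number of exceptions in $\cb$ by $O(R^CP^{4-j})$. The theorems follow
on taking $\sigma$ small and summing over dyadic ranges.

For a sequence $a$ supported on $[1,P]$ let
\begin{gather*}
f_a(\alpha)=\sum_x a(x)e(\alpha x^2),\qquad
\widehat a(\theta)=\sum_x a(x)e(\theta x),\\
T_a(n,\xi)=\sum_x a(x+n)\overline{a(x)}e(\xi x),\qquad
\|a\|_{U^3}^8=\sum_n\int_0^1|T_a(n,\xi)|^4\,d\xi .
\end{gather*}
The last formula defines the Gowers norm, without normalisation.

Choose a smooth $w:\mathbb R\to[0,1]$, supported on $[P/R,P]$ and equal to $1$
on $[2P/R,P/2]$, with total variation $2$ and $w^{(k)}\ll_k(R/P)^k$. Put
$\lambda=w\Lambda$. An integer up to $N$ has $O(P^\epsilon)$ representations as
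a sum of two squares, so for $n\in\cb$
\begin{equation}\label{circle}
\mathcal R_j(n)=\int_0^1f_\lambda(\alpha)^je(-\alpha n)\,d\alpha
+O(P^{j-2+\epsilon}/R).
\end{equation}

We compare $\lambda$ with a model built from zeros of $L$-functions, of the
kind used by Green \cite{Gr}. For a character $\chi$ modulo $d$ set
\[
F_\chi(x)=\frac1{\phi(d)}\sum_{y\bmod d}\overline\chi(y)c_d(y-x).
\]
This function factors over the prime power components of $\chi$. Suppose that
$\chi$ is induced by the primitive character $\chi^*$ modulo $r$, and that
$d=rm$. The usual evaluation of Gauss sums shows that $F_\chi=0$ unless $m$ is
square-free and prime to $r$, and that then
\begin{equation}\label{F}
F_\chi(x)=\frac r{\phi(r)}\,\overline{\chi^*}(x)\,\frac{\mu(m)c_m(x)}{\phi(m)}.
\end{equation}
Given $\chi$, a sum $\sum_\rho\pm$ runs over the zeros $\rho=\beta+i\gamma$ of
$L(s,\chi)$ with $\beta\ge1/2$ and $|\gamma|\le R^4$, taken with a minus sign.
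If $\chi$ is principal it also includes $\rho=1$, with a plus sign. We define
\[
w_\rho(x)=w(x)x^{\rho-1},\qquad
\ls(x)=\sum_{d\le R}\sum_{\chi\bmod d}F_\chi(x)\sum_\rho\pm w_\rho(x),\qquad
\lf=\lambda-\ls .
\]

By \cite[Theorem 12.2]{Mo}, the primitive characters of conductor at most $R$
have $O(R^{18(1-u)}L^C)$ such zeros with $\beta\ge u$. For conductors up to
$L^B$, the Vinogradov--Korobov region and Siegel's theorem give
$\beta\le1-L^{-4/5}$ for every such zero. Hence, summing over primitive
characters,
\begin{gather}
\sum_{r\le R}\ \sideset{}{^*}\sum_{\chi\bmod r}\sum_\rho(P/R)^{\beta-1}\ll L^C,
\label{z1}\\
\sum_{r\le L^B}\ \sideset{}{^*}\sum_{\chi\bmod r}\sum_{\rho\ne1}(P/R)^{\beta-1}
\ll\exp(-L^{1/6}).\label{z2}
\end{gather}
Inserting $c_m(x)=\sum_{u\mid(m,x)}u\mu(m/u)$ in \eqref{F}, we find that
\begin{equation}\label{typeI}
\ls(x)=\sum_{r\le R}\ \sideset{}{^*}\sum_{\chi\bmod r}\sum_\rho\pm
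w_\rho(x)\overline\chi(x)\sum_{\substack{u\mid x\\u\le R}}\zeta_{u,r},
\qquad \zeta_{u,r}\ll L^C .
\end{equation}
In particular $\lambda(x)$, $\ls(x)$ and $\lf(x)$ are all $O(\tau(x)L^C)$.

In \S3 we show that $\ls$ produces the main term. The $\alpha$ with
$|f_{\lf}(\alpha)|^2\le RP$ are harmless, so everything depends on the set
\[
\fL=\{\alpha\in[0,1]:|f_{\lf}(\alpha)|^2>RP\}.
\]
In \S4 we save a small power of $P$ in $\|\lf\|_{U^3}$. In \S5 we deduce that
the fourth moment of $f_{\lf}$ over $\fL$ is $O(P^2\exp(-c\sigma\ell))$. Here
we borrow the central idea of \cite{GP} (see also Sun \cite{Sun}): on the
multiples of a number with many prime factors, a binary quadratic form takes
each value many times, and the resulting average is controlled by the $U^3$
norm. An inequality of large sieve type lets us use this idea without
restricting the representations that we count.

This saving is less than the maximal order of the divisor function, so we
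cannot afford the customary factor $N^\epsilon$ elsewhere. In \S6 we show that
any set of at least $N^{1/2+2\sigma}$ integers has a large subset on which the
loss is only $\exp(\epsilon\ell)$. The proofs are finished in \S7, using the
generating function of the exceptional set as in Wooley \cite{Wo}.

\section{The major arcs}

This section is devoted to two lemmas.

\begin{lemma}\label{major}
Let $j=3$ or $4$. For all but $O(R^CP^{4-j})$ integers $n\in\cb$,
\[
\int_0^1f_{\ls}(\alpha)^je(-\alpha n)\,d\alpha
=\kappa_j\fS_j(n)n^{j/2-1}+O(P^{j-2}L^{-A}).
\]
\end{lemma}

\begin{lemma}\label{lower}
For all but $O(P)$ integers $n\in\cb\cap\ca_3$ we have $\fS_3(n)\gg L^{-C}$.
\end{lemma}

\subsection{Reduction to complete sums}
Put $Q=P/R^9$. Let $\fM$ be the union of the disjoint arcs
$|\alpha-a/q|\le R^7/N$ with $q\le Q$ and $(a,q)=1$, and let $\fm$ be its
complement modulo $1$. The function $f_{\ls}$ is a sum of $O(R^C)$ terms
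$\pm\Theta(\alpha)$, where
\[
\Theta(\alpha)=\sum_xF_\chi(x)w_\rho(x)e(\alpha x^2).
\]
Here $F_\chi\ll L$ has period $d\le R$, and $w_\rho^{(k)}\ll_k(R^5/P)^k$.

Write $\alpha=a/q+z$ with $(a,q)=1$, $q\le4RP$ and $|z|\le1/(4RqP)$. On $\fM$
we may take $a/q$ to be the centre of the arc. If $q>Q$, we split $x$ into
classes modulo $d$; Weyl's inequality and partial summation give
$\Theta(\alpha)\ll R^CP^{1/2}$. If $q\le Q$, we apply Poisson summation modulo
$qd$. For $h\ne0$ the phase $zx^2-hx/(qd)$ has derivative at least
$|h|/(2qd)\ge|h|R^8/(2P)$ in modulus on $[0,P]$. Repeated integration by parts
therefore gives
\begin{gather*}
\Theta(\alpha)=S(\chi,a/q)I_\rho(z)+O(P^{-10}),\\
I_\rho(z)=\int w_\rho(x)e(zx^2)\,dx\ll_kP(1+N|z|R^{-6})^{-k},
\end{gather*}
where $S(\chi,a/q)$ is the mean value of the periodic function
$F_\chi(x)e(ax^2/q)$.

It follows that $f_{\ls}\ll R^CP^{1/2}$ on $\fm$. By Bessel's inequality, $\fm$
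contributes at most $P^{j-2}/R$ to the integral in Lemma \ref{major} for all
but $O(R^CP^{4-j})$ values of $n$. The contribution of $\fM$ is
\begin{equation}\label{M}
\sum_{\chi_1,\dots,\chi_j}\Big(\sum_{q\le Q}\fs(q)\Big)
\sum_{\rho_1,\dots,\rho_j}\pm J(\rho_1,\dots,\rho_j)+O(1),
\end{equation}
where $\chi_i$ runs over the characters to moduli $d_i\le R$, and
\[
\fs(q)=\sideset{}{^*}\sum_{a\bmod q}e(-an/q)\prod_iS(\chi_i,a/q),\qquad
J=\int_{-\infty}^\infty\prod_iI_{\rho_i}(z)e(-zn)\,dz .
\]
By Fourier inversion, $2\sqrt n\,J$ is the surface integral of
$\prod_iw_{\rho_i}(x_i)$ over the sphere of radius $\sqrt n$. Hence
\begin{equation}\label{J}
J\ll P^{j-2}\prod_i(P/R)^{\beta_i-1},\qquad
J(1,\dots,1)=\kappa_jn^{j/2-1}+O(P^{j-2}/R).
\end{equation}

\subsection{The singular series}
Fix $\chi_1,\dots,\chi_j$. Write $d_i=r_im_i$ as in \eqref{F}, and put
$r=[r_1,\dots,r_j]$. By the Chinese remainder theorem
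$\fs(q)=\prod_p\fs_p(k_p)$, where $q=\prod_pp^{k_p}$ and $\fs_p(k)$ is
$\fs(p^k)$ formed with the $p$-components of the characters.

The $p$-component of $F_{\chi_i}$ is one of
\[
1,\qquad \frac p{p-1}1_{p\nmid x}-1,\qquad \frac p{p-1}\overline\chi(x),
\]
with $\chi$ primitive modulo some $p^h$ in the last case. In that case the mean
value $S$ at $a/p^k$ vanishes for $k<h$. For any character $\chi$ modulo $p^k$
we have
\[
\sum_{x\bmod p^k}\overline\chi(x)e(ax^2/p^k)
=\sum_{\xi^2=\overline\chi}\overline\xi(a)\sum_{y\bmod p^k}\xi(y)e(y/p^k).
\]
Together with the evaluation of the quadratic Gauss sum, this shows that each
$S$, as a function of the reduced residue $a$, is a combination of $O(1)$
characters with coefficients $O(p^{-k/2})$. For the second type of component
and $k=1$ the coefficients are $O(1/p)$, since the component has mean modulus
$2/p$. As $|\sum_a\xi(a)e(-an/p^k)|\le p^{k/2}(n,p^k)^{1/2}$, we obtain
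\begin{equation}\label{sp}
\fs_p(k)\ll p^{-(j-1)k/2}(n,p^k)^{1/2}.
\end{equation}

For $j=3$ let $\psi$ be the non-principal character $(\frac{-4n}{\cdot})$. For
$j=4$ let $\psi(1)=1$ and $\psi(q)=0$ for $q>1$, so that $L(1,\psi)=1$. Put
\[
\varepsilon_p=p^{-3/2}(n,p)^{1/2},\qquad
\Sigma_p=\Big(1-\frac{\psi(p)}p\Big)\sum_{k\ge0}\fs_p(k).
\]
By \eqref{sp}, the terms with $k\ge2$ total $O(\varepsilon_p)$. If
$p\nmid d_1\cdots d_j$, then $\fs_p(0)=1$ and
$\fs_p(1)=\psi(p)/p+O(\varepsilon_p)$; indeed for $j=3$ and odd $p$ the Gauss
sums give exactly $(\frac{-n}p)/p$. Otherwise $\fs_p(0)=0$. The remarks above
now show that
\begin{equation}\label{Sig}
\Sigma_p=\begin{cases}
1+O(\varepsilon_p)&\text{if }p\nmid d_1\cdots d_j,\\
O(\varepsilon_p)&\text{if }p\mid d_1\cdots d_j,\ p\nmid r,\\
O(p^{-h/2})&\text{if }p^h\,\|\,r,\ h\ge1.
\end{cases}
\end{equation}

Write $\fs$ as the Dirichlet convolution of $\psi(q)/q$ with a function
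$\mathfrak b$. Then $\sum_m\mathfrak b(m)=\prod_p\Sigma_p$. The Euler factors
of $\sum_m|\mathfrak b(m)|m^{1/4}$ are $1+O(p^{-5/4})$ when
$p\nmid nd_1\cdots d_j$ and $O(1)$ otherwise, so this sum is $O(N^\epsilon)$.
Burgess's bound \cite{Bu},
$\sum_{q\le X}\psi(q)\ll X^{1/2}N^{3/16+\epsilon}$, shows that
\[
\sum_{q>X}\frac{\psi(q)}q\ll\min(L,X^{-1/2}N^{3/16+\epsilon})
\ll X^{-1/4}N^{3/32+\epsilon}\qquad(X>0).
\]
Taking $X=Q/m$, we deduce that
\[
\sum_{q\le Q}\fs(q)=L(1,\psi)\prod_p\Sigma_p+O(N^{-1/40}).
\]
There are at most $R^8$ tuples of characters, so by \eqref{z1} and \eqref{J}
this error is negligible in \eqref{M}.

The zeros depend only on the primitive characters. When these are fixed,
\eqref{Sig} gives
\[
\sum_{m_1,\dots,m_j}\Big|L(1,\psi)\prod_p\Sigma_p\Big|
\ll Lr^{-1/3}\prod_p(1+C\varepsilon_p)\ll L^Cr^{-1/3}.
\]
By \eqref{z1}, the terms of \eqref{M} with $r>L^B$ thus contribute
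$O(P^{j-2}L^{C-B/3})$, which is acceptable for large $B$. By \eqref{z2}, so are
the terms with $r\le L^B$ and some $\rho_i\ne1$.

In the remaining terms all the characters are principal and all $\rho_i=1$. We
drop the conditions $m_i\le R$, which alters the sum over the $m_i$ by
\[
\ll LR^{-1/4}\prod_p(1+Cp^{1/4}\varepsilon_p)\ll N^\epsilon R^{-1/4}.
\]
The complete sum is an Euler product. At each $p$ the first two types of
component add up to $\frac p{p-1}1_{p\nmid x}$, so by multilinearity the sum
equals $\fS_j(n)$. We also see that
\begin{equation}\label{Sprod}
\fS_j(n)=L(1,\psi)\prod_p\big(1+O(\varepsilon_p)\big)\ll L^C.
\end{equation}
With \eqref{J}, this proves Lemma \ref{major}.

Now let $n\in\ca_3$. In the definition of $\fS_3(n)$ the factor at $2$ is $8$.
The factor at an odd $p$ is $p(p-1)^{-3}$ times the number of solutions of
$x_1^2+x_2^2+x_3^2\equiv n\pmod p$ in non-zero residues. This number is
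positive, by inspection for $p=3,5$ and by the Cauchy--Davenport theorem for
$p\ge7$. Hence \eqref{Sprod} gives $\fS_3(n)\gg L^{-C}L(1,\psi^*)$, where
$\psi^*$ is the primitive character inducing $\psi$. By the Landau--Page
theorem and \cite[Theorem 11.4]{MV}, $L(1,\psi^*)\gg1/L$ for all real primitive
characters of conductor at most $N$, with at most one exception. Since $\psi^*$
determines the square-free part of $n$, the exception affects $O(P)$ integers.
This proves Lemma \ref{lower}.

\section{Exponential sum estimates for $\lf$}

\begin{lemma}\label{fourier}
We have $\widehat{\lf}(\theta)\ll PR^{-1/2}L^C$ uniformly in $\theta$.
\end{lemma}

\begin{proof}
By definition $\ls(x)=\sum_{d\le R}\sum_{a\bmod d}^*e(-ax/d)G_{a/d}(x)$, where
\[
G_{a/d}(x)=\sum_{\chi\bmod d}
\Big(\frac1{\phi(d)}\sum_{y\bmod d}\overline\chi(y)e(ay/d)\Big)
\sum_\rho\pm w_\rho(x).
\]
By \eqref{z1}, $G_{a/d}$ is $O(L^C)$ and has total variation $O(R^4L^C)$. Thus
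$\widehat{G_{a/d}}(z)\ll R^4L^C/\|z\|$, and the fractions at distance at least
$1/(2R^2)$ from $\theta$ contribute $O(R^9)$ to $\widehat{\ls}(\theta)$. At
most one fraction $a/d=\theta-z$ remains. If $|z|>R^6/P$ it contributes
$O(PR^{-2}L^C)$. Otherwise it contributes
\begin{equation}\label{Gint}
\int G_{a/d}(x)e(zx)\,dx+O(R^7).
\end{equation}

Suppose that there is such a fraction with $|z|\le R/P$. For $P/R\le y\le P$
the explicit formula gives
\[
\sum_{x\le y}\Lambda(x)\chi(x)=\sum_\rho\pm\frac{y^\rho}\rho+O(PL^2R^{-4}).
\]
Expanding $e(ax/d)$ in characters and summing by parts, we find that
$\widehat\lambda(\theta)$ differs from \eqref{Gint} by $O(PL^2R^{-2})$.

If there is no such fraction, Dirichlet's theorem provides an approximation to
$\theta$ with denominator in $(R,P/R]$, and Vinogradov's estimate
\cite[Theorem 13.6]{IK} gives $\widehat\lambda(\theta)\ll PR^{-1/2}L^C$. It
remains to bound \eqref{Gint} when $|z|>R/P$. Where $|\gamma|/x\le\pi|z|$, the
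phase $\gamma\log x+2\pi zx$ has a monotonic derivative of size $\gg|z|$.
Elsewhere its second derivative has size $\gg|z|/P$. The first and second
derivative tests and \eqref{z1} bound the integral by
$O(L^C(P/|z|)^{1/2})$, which suffices.
\end{proof}

Our next aim is to pass from Lemma \ref{fourier} to the $U^3$ norm while
keeping a power saving. The argument is in the spirit of the degree lowering of
Peluse and Prendiville \cite{PP}, and needs no inverse theorem. In the rest of
this section $a$ is supported on $[1,P]$, with $|a|\le1$ and
$|\widehat a|\le\Delta P$, where $0<\Delta\le1$. By Parseval's identity,
\begin{equation}\label{Tsq}
\sum_n|T_a(n,\xi)|^2=\int_0^1|\widehat a(\theta)\widehat a(\theta-\xi)|^2\,d\theta
\le\Delta^2P^3 .
\end{equation}
Given $0<\delta\le1/2$, we write $X\lesssim Y$ for $X\le\delta^{-C}Y$.

\begin{lemma}\label{facts}
\textup{(i)} Let $|g|\le1$ on $[1,X]$. The $\xi$ for which
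$|\sum_{x\in I}g(x)e(\xi x)|\ge\delta X$ for some interval $I\subset[1,X]$ are
covered by $\lesssim1$ arcs of length $1/X$.

\textup{(ii)} If $|T_a(n_i,\xi_i)|\ge\delta P$ for $1\le i\le M$, then
$|T_a(n_i-n_k,\xi_i-\xi_k)|\ge\delta^2P/2$ for at least $\delta^2M^2/2$ pairs
$(i,k)$.

\textup{(iii)} Let $0<\varepsilon\le\delta/10$ and $U\ge\delta^{-C}$. If
$\|\theta_2u^2+\theta_1u+\theta_0\|\le\varepsilon$ for at least $\delta U$
integers $u\in(U,2U]$, then there is a positive integer $m\lesssim1$ with
$\|m\theta_k\|\lesssim\varepsilon U^{-k}$ for $k=1,2$.
\end{lemma}

\begin{proof}
These facts are standard. In (i) we may assume that $\delta X\ge8$. Moving the
ends of $I$ to multiples of $\delta X/8$ changes the sum by at most
$\delta X/2$, and we apply the large sieve to each of the $O(\delta^{-2})$
resulting intervals.

For (ii), the vectors $a_i(x)=a(x+n_i)e(\xi_ix)$ satisfy
$|\langle a_i,a\rangle|\ge\delta P$. Cauchy's inequality gives
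$\sum_{i,k}|\langle a_i,a_k\rangle|\ge\delta^2M^2P$, while
$|\langle a_i,a_k\rangle|=|T_a(n_i-n_k,\xi_i-\xi_k)|\le P$.

In (iii) the polynomial has discrepancy $\gg\delta$. By the Erd\H os--Tur\'an
and Weyl inequalities (see \cite[Proposition 4.3]{GT}), there is $m\lesssim1$
with $\|m\theta_k\|\lesssim U^{-k}$ for $k=1,2$. Then $m$ times the polynomial
is congruent modulo $1$ to a real polynomial with coefficients
$\pm\|m\theta_k\|$, of size $\lesssim1$ on $(U,2U]$. The latter lies within
$m\varepsilon$ of one fixed integer for $\gtrsim U$ values of $u$. Interpolate
at three of these with mutual distances $\gtrsim U$.
\end{proof}

\begin{lemma}\label{rigid}
Let $UV=P$ and $\delta^{-C_0}\le U\le V$, where $C_0$ is a sufficiently large
absolute constant. Fix $t\in\mathbb Z$ and $\vartheta\in\mathbb R$. Suppose
that for at least $\delta U$ integers $u\in(U,2U]$ there is $\xi_u$ with
\[
|T_a(ut,\xi_u)|\ge\delta P,\qquad\|u\xi_u-\vartheta\|\le1/V .
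\]
Then there is a positive integer $m\lesssim1$ such that
$\|m\xi_u\|\lesssim1/P$ for $\gtrsim U$ of these $u$.
\end{lemma}

\begin{proof}
We begin with a claim. Let $\cu$ consist of at least $\delta_1U$ of the given
$u$, where $\delta_1\le\delta$, and let $100\delta_1^{-4}\le H\le U$. Then there
are an integer $h\in[\delta_1^4H/100,H]$ and a real $\theta$ such that
\begin{equation}\label{claim}
\|h\xi_u+(u+h)\theta\|\le4/V
\end{equation}
for at least $\delta_1^CU$ elements $u\in\cu$.

To see this, cut $(U,2U]$ into at most $2U/H$ intervals of length at most $H$
and apply Lemma \ref{facts}(ii) in each. By Cauchy's inequality we obtain at
least $\delta_1^4UH/4$ pairs $u,u+h\in\cu$ with $|h|\le H$ and
$|T_a(ht,\xi_{u+h}-\xi_u)|\ge\delta_1^2P/2$. At most half of them have
$|h|<\delta_1^4H/100$, and the condition is symmetric in the pair. So one $h$
in the stated range occurs for $\gg\delta_1^4U$ values of $u$. By Lemma
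\ref{facts}(i), for some $\theta$ at least $\delta_1^CU$ of these satisfy
$\|\xi_{u+h}-\xi_u-\theta\|\le1/P$. Now \eqref{claim} follows from
\[
(u+h)\xi_{u+h}-u\xi_u=h\xi_u+(u+h)(\xi_{u+h}-\xi_u).
\]

Apply the claim first with $\delta_1=\delta$ and $H=100\delta^{-4}$. Dividing
\eqref{claim} by $h$ and choosing the most popular of the $h$ branches, we find
a set $\cu_1$ of size $\gtrsim U$ on which
\[
\xi_u\equiv\theta_1u+\theta_0+\varepsilon_u\pmod1,\qquad
|\varepsilon_u|\le4/V .
\]
Apply the claim next to $\cu_1$, with $H=\delta^{C_1}U$. We obtain $h$ with
$U\lesssim h\le H$, and reals $\mu_1,\mu_0$, such that
\[
\|h\varepsilon_u-\mu_1u-\mu_0\|\le4/V
\]
for at least $\delta^{C_2}U$ elements of $\cu_1$, where $C_2$ does not depend
on $C_1$. For these elements $\|\mu_1u+\mu_0\|\le8H/V\le8\delta^{C_1}$. We take
$C_1=C_2+7$. Then Lemma \ref{facts}(iii) shows that $\mu_1$ is a fraction with
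denominator $\lesssim1$ plus a real $\mu_1'$ with $|\mu_1'|\lesssim1/U$. Fix
the class of $u$ modulo that denominator. For some constant $\mu_0'\in[0,1)$,
the number $h\varepsilon_u-\mu_1'u-\mu_0'$ is then within $4/V$ of an integer
of size $\lesssim1$, and we fix this integer too. Dividing by $h$, we see that
for $\gtrsim U$ values of $u$ the number $\varepsilon_u$ is a linear function
of $u$, up to an error $4/(hV)\lesssim1/P$. For these $u$, therefore,
\[
\|\xi_u-\theta_1'u-\theta_0'\|\lesssim1/P,\qquad
\|\theta_1'u^2+\theta_0'u-\vartheta\|\lesssim1/V,
\]
with suitable $\theta_1',\theta_0'$. By Lemma \ref{facts}(iii) there is
$m\lesssim1$ with $\|m\theta_1'\|\lesssim1/(UP)$ and
$\|m\theta_0'\|\lesssim1/P$. The lemma follows.
\end{proof}

For $b:\mathbb Z\to\mathbb C$ define a seminorm by
\[
\|b\|_a^2=\sum_{h_1,h_2}\Big|\sum_xb(x)\overline{a(x+h_1)a(x+h_2)}\,
a(x+h_1+h_2)\Big|^2 .
\]
When $b$ is supported on $[1,P]$, opening the square gives
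\begin{equation}\label{semi}
\|b\|_a^2=\sum_n\int_0^1T_b(n,\xi)\overline{T_a(n,\xi)}\,|T_a(n,\xi)|^2\,d\xi .
\end{equation}
Thus $\|a\|_a^2=\|a\|_{U^3}^8$, and $\|b\|_a^2\ll P^3\|b\|_{U^3}^2$ by
H\"older's inequality.

\begin{lemma}\label{bilinear}
Let $1/2\le U\le P^{1/2}$, let $I\subset[1,P]$ be an interval, and let
\[
b(x)=1_I(x)\sum_{\substack{uv=x\\U<u\le2U}}\zeta_u\eta_v,\qquad
|\zeta_u|,|\eta_v|\le1 .
\]
\textup{(i)} We have $\|b\|_a^2\ll P^{4+\epsilon}(U^{-1}+\Delta)^c$.

\noindent\textup{(ii)} If $\eta_v=\chi(v)v^{i\gamma}$, with $\chi$ primitive
modulo $r\le R$ and $|\gamma|\le R^4$, then
$\|b\|_a^2\ll P^{4+\epsilon}\Delta^c$.
\end{lemma}

\begin{proof}
Put $V=P/U$ and take $\eta_v=0$ outside $[1,V]$. Write $b=\sum_u\zeta_ub_u$,
where $b_u$ is supported on the multiples of $u$ and $b_u(uv)=\eta_v1_I(uv)$.

(i) The sum $T_{b_u}(n,\xi)$ vanishes unless $n=ut$ with $|t|\le V$, and then
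its modulus is at most $M(t,u\xi)$, where
\[
M(t,\theta)=\max_{I'}\Big|\sum_{v\in I'}\eta_{v+t}\overline{\eta_v}e(\theta v)\Big|
\le V,
\]
the maximum being over intervals. By Cauchy's inequality, \eqref{semi} and the
bound $\int_0^1|T_a(n,\xi)|^2d\xi\le P$,
\[
\|b\|_a^2\le2U\sum_u\|b_u\|_a^2
\le2UP\sum_u\sum_{|t|\le V}\max_\xi|T_a(ut,\xi)|M(t,u\xi).
\]
Denote the double sum by $100\delta UV^2P$. Then $\delta\le1/2$ and
$\|b\|_a^2\ll\delta P^4$. We may assume that $U$ exceeds a large fixed power of
$1/\delta$, since otherwise we are done.

For at least $\delta V$ values $t\ne0$ there are at least $\delta U$ values of
$u$ admitting a $\xi_u$ with $|T_a(ut,\xi_u)|\ge\delta P$ and
$M(t,u\xi_u)\ge\delta V$. For each such $t$, Lemma \ref{facts}(i) places
$\gtrsim U$ of the points $u\xi_u$ in one arc of length $1/V$. So Lemma
\ref{rigid} applies, with a power of $\delta$ in place of $\delta$. Hence for
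$\gtrsim P$ pairs $(u,t)$ the frequency $\xi_u$ is within $\lesssim1/P$ of a
fraction with denominator $\lesssim1$. Such frequencies are covered by
$\lesssim1$ arcs of length $\delta/(20P)$. Therefore a single $\xi$ satisfies
$|T_a(ut,\xi)|\ge\delta P/2$ for $\gtrsim P$ pairs $(u,t)$. Each product $ut$
occurs $O(P^\epsilon)$ times, so \eqref{Tsq} yields
$\delta^C\ll P^\epsilon\Delta^2$. This proves (i).

(ii) Put $K=r(1+|\gamma|)$. We bound $\|b_u\|_a$ in two ways. Opening the
square and using \eqref{Tsq}, we have for every $\theta$
\[
\|e(\theta\,\cdot)\|_a^2\le\sum_n|T_a(n,0)|^3\le\Delta^2P^4 .
\]
Expanding $\chi$ in additive characters and summing by parts, we get
$\int_0^1|\widehat{b_u}|\ll KL^2$. Hence
$\|b_u\|_a^2\ll K^2\Delta^2P^{4+\epsilon}$.

For the second bound let $F(v)=v(v+h_1+h_2)/((v+h_1)(v+h_2))$. Then
\[
\|b_u\|_{U^3}^8\le P\sum_{|h_1|,|h_2|\le P}
\Big|\sum_v\chi(F(v))F(v)^{i\gamma}\Big|.
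\]
Here $v$ runs over an interval on which the four linear factors lie in $[1,P]$,
and $\chi(F(v))=0$ unless all four are prime to $r$. By partial summation the
inner sum is $Y(h_1,h_2)\int F(v)^{i\gamma}dv+O(KL)$, where $Y(h_1,h_2)$ is the
mean of $\chi(F(v))$ modulo $r$. Since
\[
\frac{F'}F(v)=\frac{h_1h_2(2v+h_1+h_2)}{v(v+h_1)(v+h_2)(v+h_1+h_2)}
=\int_0^1\!\!\int_0^1\frac{2h_1h_2\,dt_1dt_2}{(v+t_1h_1+t_2h_2)^3},
\]
the first derivative test bounds the integral by
$O(\min(P,P^3/|\gamma h_1h_2|))$.

The mean of $|Y|$ over $h_1,h_2$ modulo $r$ factors over the prime powers
$p^k\,\|\,r$. For $k=1$ the factor is $O(p^{-1/2})$, since Weil's bound applies
when $p\nmid h_1h_2(h_1+h_2)$. For $k\ge2$ put $k'=\lfloor k/2\rfloor\ge k/3$.
As $\chi$ is primitive, the sum over a class $v$ modulo $p^{k-k'}$ vanishes
unless $p^{k'}\mid h_1h_2(2v+h_1+h_2)$. So the factor is $O(k^2p^{-k'})$, and
the mean of $|Y|$ is $O(r^{-1/3+\epsilon})$. Altogether
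\[
\|b_u\|_{U^3}^8\ll P^{4+\epsilon}\min\big(r^{-1/3},(1+|\gamma|)^{-1}\big)+P^3KL
\ll P^{4+\epsilon}K^{-1/4}.
\]
Thus $\|b\|_a^2\ll U^2P^{4+\epsilon}\min(K^2\Delta^2,K^{-1/16})
\le U^2P^{4+\epsilon}\Delta^{2/33}$. We use this when $U\le\Delta^{-1/66}$, and
(i) otherwise.
\end{proof}

\begin{lemma}\label{gowers}
We have $\|\lf\|_{U^3}\ll P^{1/2}R^{-c}$.
\end{lemma}

\begin{proof}
Take $a=\lf/M$, where $M=\max(1,\max|\lf|)\ll P^\epsilon$. By Lemma
\ref{fourier} we may take $\Delta=R^{-1/3}$. It suffices to show that
$\|\lambda\|_a^2$ and $\|\ls\|_a^2$ are $O(P^{4+\epsilon}R^{-c})$. As Lemma
\ref{bilinear} is uniform in $I$, a weight depending on $x$ may be removed by
partial summation, at the cost of its total variation. The bound for $\ls$ thus
follows from \eqref{typeI}, \eqref{z1} and Lemma \ref{bilinear}(ii).

To $\lambda$ we apply Vaughan's identity with both parameters equal to
$P^{1/3}$, writing $\log v=\log x-\log u$ where necessary. We split $u$
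dyadically, first interchanging $u$ and $v$ in the terms with $u>P^{1/2}$.
Since $x\ge P/R$, we obtain $O(L)$ sums as in Lemma \ref{bilinear}, multiplied
by weights of variation $O(P^\epsilon)$. In each of them $U\ge P^{1/4}$ or
$\eta_v=1$, so one of the two parts of that lemma gives the required bound.
\end{proof}

\section{Large values of $f_{\lf}(\alpha)$}

Let $a$ be any sequence supported on $[1,P]$, and let $D\le N$ be odd and
square-free. Put
\begin{gather*}
\nu(h)=\sum_{x^2-y^2=h}a(x)\overline{a(y)},\\
\Phi_D(\alpha)=\sum_{k\bmod D}|f_a(\alpha+k/D)|^2=D\sum_m\nu(Dm)e(\alpha Dm).
\end{gather*}
The set $\fK_D=\{\alpha:\Phi_D(\alpha)>2D\nu(0)\}$ is invariant modulo $1$
under translation by $1/D$. On it $\Phi_D\le2(\Phi_D-D\nu(0))$, so Parseval's
identity gives
\begin{equation}\label{K}
\int_{\fK_D}\Phi_D(\alpha)^2\,d\alpha\le4D^2\sum_{m\ne0}|\nu(Dm)|^2 .
\end{equation}

Since the squares miss about half of the classes modulo each prime, the
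argument of the arithmetic large sieve (see \cite{Mo}) shows that $\Phi_D$
exceeds each of its terms by a factor of about $\tau(D)$. We need a stronger
form of this, which we obtain by the Stein--Tomas argument.

\begin{lemma}\label{local}
Let $\Gamma_D=\prod_{p\mid D}(\frac12+p^{-1/8})$. Then
$\Gamma_D\ll\exp(\epsilon\ell)/\tau(D)$, and
\[
\sum_{k\bmod D}|f_a(\alpha+k/D)|^{8/3}\le\big(\Gamma_D\Phi_D(\alpha)\big)^{4/3}.
\]
\end{lemma}

\begin{proof}
The first assertion holds because
$\sum_{p\mid D}p^{-1/8}\ll\omega(D)^{7/8}\ll L^{7/8}$.

Let $\Pi_D$ be the orthogonal projection onto the span of the functions
$k\mapsto e(kr/D)$ with $r$ a square modulo $D$. It fixes
$k\mapsto f_a(\alpha+k/D)$. So it suffices to prove that
$\|\Pi_D\|_{2\to8/3}^2\le\Gamma_D$, all norms being taken with counting
measure. By the Chinese remainder theorem $\Pi_D$ is the tensor product of the
$\Pi_p$, and by Minkowski's inequality its norm is at most the product of their
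norms. Now $\Pi_p$ is convolution with
\[
\frac1{2p}\Big(1+\sum_{x\bmod p}e(kx^2/p)\Big).
\]
Hence $\Pi_p-\frac12\mathrm{Id}$ has entries of modulus at most $p^{-1/2}$, and
its $2\to2$ norm is $\frac12$. By the Riesz--Thorin theorem its $8/5\to8/3$
norm is at most $p^{-1/8}$. As $\Pi_p=\Pi_p\Pi_p^*$, we conclude that
$\|\Pi_p\|_{2\to8/3}^2=\|\Pi_p\|_{8/5\to8/3}\le\frac12+p^{-1/8}$.
\end{proof}

\begin{lemma}\label{fourth}
We have $\int_{\fL}|f_{\lf}(\alpha)|^4\,d\alpha\ll P^2\exp(-c\sigma\ell)$.
\end{lemma}

\begin{proof}
Take $a=\lf$, and let $D$ be the product of the odd primes up to $c_1\log R$,
where $c_1$ is a small absolute constant. Then $D\le R^{2c_1}$ and
$\tau(D)\ge\exp(c\sigma\ell)$. Since $\nu(0)\ll PL^C$, we have
$\fL\subset\fK_D$. The $4$-norm of a vector does not exceed its $8/3$-norm, so
Lemma \ref{local} and \eqref{K} give
\begin{equation}\label{L4}
\int_{\fL}|f_a|^4\le\frac{\Gamma_D^2}D\int_{\fK_D}\Phi_D^2
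\le4\Gamma_D^2D\sum_{m\ne0}|\nu(Dm)|^2 .
\end{equation}

If $D\mid x^2-y^2$, there are exactly $\tau((x,D))$ factorisations $D=kl$ with
$k\mid x+y$ and $l\mid x-y$. Put $a'(x)=a(x)/\tau((x,D))$, and let $a,a'$
vanish off the integers. For $kl=D$ and $s,t\in\mathbb Z$ define
\[
X_k(s,t)=a'\Big(\frac{ks+lt}2\Big)\,\overline a\Big(\frac{ks-lt}2\Big),\qquad
X=\frac1{\tau(D)}\sum_{k\mid D}X_k .
\]
Then $\nu(Dm)=\tau(D)\sum_{st=m}X(s,t)$, and $X$ vanishes unless $|st|\le N/D$.
For fixed $k$, each of the arguments $x,y$ determines the other modulo $D$.
Using $\tau(x)^4\tau(y)^4\le\tau(x)^8+\tau(y)^8$, we get
\begin{equation}\label{diag}
\sum_{s,t}\big(|X_k|^2+|X_k|^4\big)\ll L^CN/D .
\end{equation}

Next let $kl=k'l'=D$ with $k\ne k'$. We bound $\sum_{s,t}X_k\overline{X_{k'}}$
as in \cite[\S2]{GP}. The summand is a product $\prod_{i=1}^4g_i(\Psi_i(s,t))$,
where the $g_i$ are $O(P^\epsilon)$ and supported on $[1,2P]$, and the $\Psi_i$
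are the forms $ks\pm lt$, $k's\pm l't$. Choose a prime $p\in(8DP,16DP]$. The
forms are pairwise independent modulo $p$. Split $g_3$ and $g_4$ into residue
classes modulo $2D$, and keep the pairs of classes which are attained by
$(\Psi_3,\Psi_4)$ on $\mathbb Z^2$. For such a pair, a point modulo $p$ at
which the last two factors are non-zero is the reduction of an integer point
with $|s|,|t|\le2P$. At that point $|ks\pm lt|\le4DP$. So the sum is unchanged
when we regard the $g_i$ as functions modulo $p$ and sum over $s,t$ modulo $p$.

The generalised von Neumann inequality (see \cite[Theorem 2.3]{GW}) states that
for four pairwise independent forms and functions bounded by $1$, the mean of
such a product is at most the normalised $U^3(\mathbb Z/p\mathbb Z)$ norm of
any one of the functions. For $g_2(x)=\overline a(x/2)$ that norm is
$p^{-1/2}\|a\|_{U^3}$. By Lemma \ref{gowers},
\[
\sum_{s,t}X_k\overline{X_{k'}}\ll D^2P^\epsilon p^{3/2}\|a\|_{U^3}
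\ll D^4P^{2+\epsilon}R^{-c}\ll N/D^2,
\]
provided that $c_1$ is small enough. With \eqref{diag}, this gives
$\sum|X|^2\ll L^CN/(D\tau(D))$. We also have $\sum|X|^4\ll L^CN/D$. By the
inequalities of Cauchy and H\"older,
\begin{align*}
\sum_{m\ne0}\frac{|\nu(Dm)|^2}{\tau(D)^2}
&\ll\sum_{st\ne0}\tau(|st|)|X(s,t)|^2\\
&\ll\Big(\sum|X|^2\Big)^{1/2}\Big(\sum|X|^4\Big)^{1/4}
\Big(\sum_{m\le N/D}\tau(m)^5\Big)^{1/4}\ll\frac{L^CN}{D\tau(D)^{1/2}} .
\end{align*}
So \eqref{L4} is $O(N\exp(\epsilon\ell)\tau(D)^{-1/2})$, and the lemma follows.
\end{proof}

\section{A mean value for the exceptional set}

The differences of a set may have many prime factors because the set lies in a
single residue class. We show that for large sets this is essentially the only
possible reason. Passing to a class in which a set has no further concentration
is a familiar device in combinatorics; compare \cite{GS}.

\begin{lemma}\label{spread}
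Let $\cz\subset\cb$ and $|\cz|\ge N^{1/2+2\sigma}$. There are an odd
square-free $W\le P$ and a set $\cy\subset\cz$, lying in one class modulo $W$,
such that $|\cy|\ge N^{1/2+\sigma}$ and, for every fixed $\eta\in(0,1)$,
\[
\sum_{\substack{n,n'\in\cy\\n\ne n'}}2^{\omega(n-n')}
\ll\tau(W)\exp(\eta\ell)|\cy|^2 .
\]
\end{lemma}

\begin{proof}
Among all odd square-free $W\le N$ and all intersections $\cy$ of $\cz$ with a
class modulo $W$, choose a pair maximising $W^\sigma|\cy|$. Then
$|\cy|\ge N^{1/2+\sigma}$, which forces $W\le P$.

Fix an even integer $k>1/\eta$ and put $Q=P^{1/k}\le N^{1/4}$. Let $\cq$ be the
set of square-free $q\le Q$ prime to $2W$. Write $\varpi(n,d)$ for the
proportion of $\cy$ congruent to $n$ modulo $d$. By maximality,
$\varpi(n,d)\le d^{-\sigma}$ for $d\in\cq$. Put
\[
g_q(n)=\frac1{|\cy|}\sum_{n'\in\cy}c_q(n-n'),\qquad
E(q)=\sideset{}{^*}\sum_{a\bmod q}\Big|\frac1{|\cy|}\sum_{n\in\cy}e(an/q)\Big|^2 .
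\]
Then $E(q)$ is both the mean of $g_q$ over $\cy$ and the mean of $g_q^2$ over a
period. Our main task is to prove that
\begin{equation}\label{level}
E:=\sum_{q\in\cq}E(q)\ll QN^{-2\delta},\qquad\delta=\sigma^2/(10k^3).
\end{equation}

Let $n\in\cy$ and $d'\in\cq$. A non-zero difference $n-n'$ has $O(N^\epsilon)$
divisors, so
\begin{equation}\label{coll}
\sum_{m\in\cq,\ d'\mid m}\varpi(n,m)\ll N^\epsilon\varpi(n,d')+Q/|\cy|
\ll N^\epsilon(d')^{-\sigma}.
\end{equation}
We have $|g_q(n)|\le\sum_{m\mid q}m\varpi(n,m)$. For $d\in\cq$ we apply
\eqref{coll} to each $d'=(d,m)$ and obtain
\begin{equation}\label{point}
\sum_{q\in\cq,\ d\mid q}|g_q(n)|\le\frac Qd\sum_{m\in\cq}(d,m)\varpi(n,m)
\ll N^\epsilon Qd^{-\sigma}.
\end{equation}
In particular $E\ll N^\epsilon Q$.

Put $H=N^{\sigma/(4k^2)}$. Call $(q_1,\dots,q_k)\in\cq^k$ good if
$(q_i,q_{i'})\le H$ whenever $i\ne i'$, and let $G$ be the sum of
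$g_{q_1}\cdots g_{q_k}$ over the good tuples. In any other tuple some $q_i$ is
a multiple of a divisor $d>H$ of another entry. Hence \eqref{point} gives
\[
\Big(\sum_{q\in\cq}g_q(n)\Big)^k=G(n)+O(N^\epsilon PH^{-\sigma})\qquad(n\in\cy).
\]
Since $k$ is even, convexity shows that
\begin{equation}\label{Ek}
E^k\le\frac1{|\cy|}\sum_{n\in\cy}G(n)+O(N^\epsilon PH^{-\sigma}).
\end{equation}

Consider a good tuple. The product $g_{q_1}\cdots g_{q_k}$ has mean square at
most
\[
\frac{q_1\cdots q_k}{[q_1,\dots,q_k]}\prod_iE(q_i)\le H^{k^2}\prod_iE(q_i)
\]
over a period. Its frequencies are reduced fractions whose denominators $r$
divide $q_1\cdots q_k$ and are divisible by every prime dividing exactly one
$q_i$. Thus $q_1\cdots q_k/r$ is an integer not exceeding $H^{k^2}$, and a
given $r$ arises from $O(N^\epsilon H^{k^2})$ good tuples. By Cauchy's
inequality, the squared moduli of the Fourier coefficients of $G$ have sum
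\[
\ll N^\epsilon H^{2k^2}E^k\ll N^{\sigma/2+\epsilon}P .
\]
All the denominators are at most $Q^k=N^{1/2}$, so the large sieve gives
$\sum_{n\le N}G(n)^2\ll N^{1+\sigma/2+\epsilon}P$. As
$|\cy|\ge N^{1/2+\sigma}$, the mean of $G$ over $\cy$ is
$O(PN^{\epsilon-\sigma/4})$. Now \eqref{Ek} yields
$E^k\ll N^\epsilon Q^kH^{-\sigma}$, and \eqref{level} follows.

Put $y=L^{2/\eta}$. Call a pair $n\ne n'$ in $\cy$ bad if $n-n'$ has more than
$\eta\ell$ prime factors not dividing $2W$. At most $L/\log y=\eta\ell/2$ of
these exceed $y$. The product of the others is at least
$\lfloor\eta\ell/2\rfloor!=N^{\eta/2+o(1)}>Q$. So $n-n'$ has a divisor
$d\in\cq$ with $d>Q/y$ and no prime factor above $y$. The proportion of pairs
with $d\mid n-n'$ is $d^{-1}\sum_{q\mid d}E(q)$. Writing $d=qm$, we see that
the proportion of bad pairs is at most
\[
\sum_{q\in\cq}\frac{E(q)}q
\sum_{\substack{m>Q/(qy)\\p\mid m\Rightarrow p\le y}}\frac{\mu^2(m)}m .
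\]
By \eqref{level}, the terms with $q>QN^{-\delta}$ contribute $O(LN^{-\delta})$.
In the other terms Rankin's trick bounds the inner sum by
\[
(y/N^\delta)^{\eta/4}\prod_{p\le y}(1+p^{\eta/4-1})\ll N^{\epsilon-\delta\eta/4},
\]
because $y^{\eta/4}=L^{1/2}$. Moreover $E(q)/q$ is at most the mean of
$\varpi(n,q)$ over $\cy$, so $\sum_qE(q)/q\ll N^\epsilon$ by \eqref{coll}.
Hence the proportion of bad pairs is $O(N^{-\delta\eta/5})$. Since
$2^{\omega(n-n')}\ll N^\epsilon$, they contribute $O(|\cy|^2)$ to the sum in
the lemma. Every other pair contributes at most $2\tau(W)2^{\eta\ell}$.
\end{proof}

\begin{lemma}\label{mixed}
Let $\cy$ be as in Lemma \ref{spread}, and let
$Z(\alpha)=\sum_{n\in\cy}z_ne(-\alpha n)$ with $|z_n|\le1$. Fix $B>0$. Suppose
that $a$ is supported on the $x\in[1,P]$ with $\tau(x)\le L^B$, and that
$|a|\le1$. Then
\[
\int_0^1|f_a(\alpha)|^{8/3}|Z(\alpha)|^{4/3}\,d\alpha
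\ll\exp(\epsilon\ell)P^{2/3}|\cy|^{4/3}.
\]
\end{lemma}

\begin{proof}
Let $x^2-y^2=h\ne0$ with $a(x)\ne0$. Then $g=(x+y,x-y)$ divides both $h$ and
$2x$, so it has $O(\log L)$ distinct prime factors. As $h$ has $O(L)$ prime
power divisors, there are at most $\exp(O(\log^2L))$ choices for $g$. Given
$g$, there are at most $2^{\omega(h)}$ choices for $x+y$. Therefore
\begin{equation}\label{nu}
\nu(0)\le P,\qquad\nu(h)\ll\exp(\epsilon\ell)2^{\omega(h)}\quad(h\ne0).
\end{equation}
By \eqref{nu}, Lemma \ref{spread} and \eqref{K}, we have
\begin{gather*}
\int_0^1|f_a|^4\ll\exp(\epsilon\ell)N,\qquad
\int_0^1|f_aZ|^2\ll\exp(\epsilon\ell)\tau(W)|\cy|^2,\\
\frac1W\int_{\fK_W}\Phi_W^2\ll\exp(\epsilon\ell)\tau(W)^2N .
\end{gather*}

The function $|Z|$ has period $1/W$. So Lemma \ref{local} and H\"older's
inequality give
\[
\int_{\fK_W}|f_a|^{8/3}|Z|^{4/3}
\le\frac1W\int_{\fK_W}(\Gamma_W\Phi_W|Z|)^{4/3}
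\le\Big(\Gamma_W\int_0^1|f_aZ|^2\Big)^{2/3}
\Big(\frac{\Gamma_W^2}W\int_{\fK_W}\Phi_W^2\Big)^{1/3}.
\]
The factors $\Gamma_W$ cancel the factors $\tau(W)$, and we obtain the required
bound. On the complement $\fK'$ of $\fK_W$,
\[
\int_{\fK'}|f_aZ|^2=\frac1W\int_{\fK'}\Phi_W|Z|^2\le2P|\cy|\le|\cy|^2 .
\]
By H\"older's inequality $\fK'$ contributes at most
$|\cy|^{4/3}(\int_0^1|f_a|^4)^{1/3}$, which is again acceptable.
\end{proof}

\section{Proof of Theorems 1--3}

For $j=3,4$ let $\cz_j$ be the set of $n\in\cb$ with
\begin{equation}\label{exc}
\Big|\int_0^1\big(f_\lambda(\alpha)^j-f_{\ls}(\alpha)^j\big)e(-\alpha n)\,d\alpha\Big|
>P^{j-2}L^{-A}.
\end{equation}
By \eqref{circle} and Lemma \ref{major}, Theorems \ref{th2} and \ref{th3}
follow once we show that $|\cz_j|\ll R^CP^{4-j}$.

\begin{proof}[Proof of Theorem \ref{th2}]
We first remove the integers with many divisors. By van der Corput's inequality
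(see \cite{La}), $\tau(m)^2\ll\sum_{d\mid m,\,d\le\sqrt m}\tau(d)^C$. The
congruence $x^2\equiv n\pmod{p^k}$ has at most $4p^{\lfloor k/2\rfloor}$
solutions. Hence $\sum_{x<\sqrt n}\tau(n-x^2)^2\ll PL^C$, and by Cauchy's
inequality
\begin{equation}\label{div}
\sum_{\substack{x_1^2+x_2^2+x_3^2=n\\x_i\ge1}}\tau(x_1)^4
\le\sum_{x<\sqrt n}\tau(x)^4\tau(n-x^2)\ll PL^C\qquad(n\in\cb).
\end{equation}
Let $a$ and $b$ be the restrictions of $\lambda$ and $\ls$ to the $x$ with
$\tau(x)\le L^B$. Both are $O(L^{B+C})$. In \eqref{exc} we replace
\[
f_\lambda^3-f_{\ls}^3=f_{\lf}(f_\lambda^2+f_\lambda f_{\ls}+f_{\ls}^2)
\quad\text{by}\quad f_{\lf}(f_a^2+f_af_b+f_b^2).
\]
Each omitted representation has weight $O(L^{C-B}\max_i\tau(x_i)^4)$. By
\eqref{div} the integral changes by $O(PL^{C-B})$, which is less than
$\frac12PL^{-A}$ if $B$ is large.

Suppose now that $|\cz_3|\ge N^{1/2+2\sigma}$, and take $\cy\subset\cz_3$ from
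Lemma \ref{spread}. Summing over $n\in\cy$ with suitable coefficients $z_n$ of
modulus $1$, we obtain
\begin{equation}\label{final}
PL^{-A}|\cy|\ll\int_0^1|f_{\lf}(\alpha)g(\alpha)^2Z(\alpha)|\,d\alpha,
\end{equation}
where $g$ is $f_a$ or $f_b$. By Lemmas \ref{fourth} and \ref{mixed}, the set
$\fL$ contributes at most
\[
\Big(\int_{\fL}|f_{\lf}|^4\Big)^{1/4}
\Big(\int_0^1|g|^{8/3}|Z|^{4/3}\Big)^{3/4}
\ll P|\cy|\exp\big((\epsilon-c\sigma)\ell\big).
\]
Since $|\cy|\ge PR^2$, the rest of $[0,1]$ contributes at most
\[
(RP)^{1/2}\Big(\int_0^1|g|^4\Big)^{1/2}\Big(\int_0^1|Z|^2\Big)^{1/2}
\ll R^{1/2}P^{3/2+\epsilon}|\cy|^{1/2}\ll P^{1+\epsilon}R^{-1/2}|\cy| .
\]
For small $\epsilon$ and large $N$ these bounds contradict \eqref{final}. Hence
$|\cz_3|<PR^4$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th1}]
Apply Theorem \ref{th2} with $A$ larger than the constant $C$ in Lemma
\ref{lower}. Then $\mathcal R_3(n)>0$ for all but $O(N^{1/2+\epsilon})$
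integers $n\in\cb\cap\ca_3$. Summation over dyadic ranges gives the theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th3}]
Let $a$ be $\lambda$ or $\ls$, and form $Z(\alpha)$ with the whole of $\cz_4$
in place of $\cy$. Cauchy's inequality and the divisor bound give
\begin{gather*}
\int_0^1|f_a|^4\le\sum_{x,y}\tau(x^2+y^2)|a(x)a(y)|^2\ll P^2L^C,\\
\int_0^1|f_aZ|^2\ll P^\epsilon\big(P|\cz_4|+|\cz_4|^2\big).
\end{gather*}
For suitable $z_n$ and one of the two choices of $a$, \eqref{exc} shows that
\[
P^2L^{-A}|\cz_4|\ll\int_0^1|f_{\lf}f_a^3Z| .
\]
On $\fL$ we use $|Z|\le|\cz_4|$, H\"older's inequality and Lemma \ref{fourth}.
Elsewhere we use $|f_{\lf}|\le(RP)^{1/2}$ and Cauchy's inequality. This gives
\[
P^2L^{-A}|\cz_4|\ll P^2|\cz_4|\exp(-c\sigma\ell)
+R^{1/2}P^{3/2+\epsilon}\big(P|\cz_4|+|\cz_4|^2\big)^{1/2},
\]
and so $|\cz_4|\ll R^2$.
\end{proof}

\end{document}
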